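\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title[Stability of the capacitary Brunn--Minkowski inequality]
{Sharp stability of the Brunn--Minkowski inequality for $p$-capacity of compact sets}
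\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative form of the capacitary Brunn--Minkowski inequality for arbitrary compact sets in $\R^n$ and every $1<p<\infty$. Suppose that two sets of unit capacity have a Minkowski combination of capacity at most $1+\de$. If $n\geq3$, then after a translation every boundary point of their common convex hull lies within distance $C\de^{1/n}$ of both sets. The exponent $1/n$ is optimal. In the plane we obtain $C\de^{1/2}\log(1/\de)$, which is optimal up to the logarithm. The case $\de=0$ is Akman's characterization of equality. The estimates appear to be new even for the Newtonian capacity of convex bodies.
\end{abstract}
\maketitle

\section{Introduction}

Two sets which nearly give equality in the classical Brunn--Minkowski inequality are nearly convex and nearly homothetic. For convex bodies this was quantified in the Hausdorff distance by Diskant \cite{D} and Groemer \cite{Gr}, and in measure by Figalli, Maggi, and Pratelli \cite{FMP}. For general sets, Figalli and Jerison \cite{FJ} obtained a power rate, and Figalli, van Hintum, and Tiba \cite{FHT} found the optimal one.

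Let $\Phi$ be the $p$-capacity, raised to the power which makes it homogeneous of degree one and normalized to be $1$ on the closed unit ball $\bar B$. For $1<p<n$ it is a multiple of $\Capa_p^{1/(n-p)}$, and for $p=n=2$ it is logarithmic capacity (see Section~\ref{sec2}). The inequality
\begin{equation}\label{BM}
\Phi(\la E_1+(1-\la)E_2)\geq\la\Phi(E_1)+(1-\la)\Phi(E_2)
\end{equation}
for convex bodies goes back to Borell \cite{B} in the Newtonian case, where Caffarelli, Jerison, and Lieb \cite{CJL} determined when equality holds. Other values of $p$, and more general operators, were treated in \cite{CS,CC,AGHLV,ALSV}. Akman \cite{A} recently proved \eqref{BM} for all nonempty compact sets and all $1<p<\infty$. He also showed that, for positive capacities and $0<\la<1$, equality means that the sets become convex and homothetic once their bounded complementary components are filled in. Clark and Laugesen \cite{CL1,CL2} then obtained such results for a range of Riesz capacities, and in \cite{CL1} they suggested looking for quantitative versions.

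Ghilli and Salani \cite{GS} proved stability estimates for the torsional rigidity of convex bodies. We have not found a stability estimate for \eqref{BM} in the literature, even for convex bodies. In this article we prove one for all compact sets. Put $\omega(0)=0$ and, for $0<\de\leq1/2$,
\[
\omega(\de)=\de^{1/n}\quad\text{if }n\geq3,\qquad
\omega(\de)=\de^{1/2}\log(1/\de)\quad\text{if }n=2.
\]

\begin{mytheorem}\label{thmA}
Let $n\geq2$, $1<p<\infty$, $0<\la<1$, and $D\geq1$. There are $C,\nu>0$, depending only on $n,p,\la,D$, with the following property. Let $E_1,E_2\subset\R^n$ be compact sets of diameter at most $D$ such that
\[
\Phi(E_1)=\Phi(E_2)=1,\qquad \Phi(\la E_1+(1-\la)E_2)\leq1+\de,\qquad 0\leq\de\leq\tfrac12.
\]
Then, after a translation of $E_2$, the convex hull $K=\co(E_1\cup E_2)$ satisfies
\begin{itemize}
\item[(a)] $\partial K\subset E_i+C\omega(\de)\bar B$ for $i=1,2$,
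\item[(b)] $\Phi(K)\leq1+C\de^{\nu}$.
\end{itemize}
\end{mytheorem}

Sets of arbitrary positive capacities $a_1,a_2$ reduce to this case on replacing $E_i$ by $E_i/a_i$ and $\la$ by $\la a_1/(\la a_1+(1-\la)a_2)$. When $\de=0$, part (a) says that $\partial K\subset E_i\subset K$, so both filled sets equal $K$. This is the necessity in \cite[Theorem~A(d)]{A}, which our proof does not use. Part (a) concerns $\partial K$ rather than $K$ because capacity does not detect cavities.

\begin{corollary}\label{cor}
In Theorem~\ref{thmA}, the Hausdorff distance between $\co E_1$ and the translate of $\co E_2$ is at most $C\omega(\de)$, and $\partial(\co E_i)\subset E_i+2C\omega(\de)\bar B$.
\end{corollary}

The exponent in (a) cannot be improved for any $n$ or $p$, even if $E_1=E_2$.

\begin{mytheorem}\label{thmB}
Let $n\geq2$ and $1<p<\infty$. For every small $r>0$ there is a compact set $E$ of diameter at most $3$ such that $\Phi(E)=1$, $\Phi(\la E+(1-\la)E)\leq1+C(n,p)r^n$ for all $0<\la<1$, and every compact convex set containing $E$ has a boundary point at distance at least $r/2$ from $E$.
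\end{mytheorem}

\begin{remark}\label{rmkD}
For $p>n$ the bound on the diameters is automatic, since a pair of points has positive capacity. For $p\leq n-1$ the constant must depend on $D$. Indeed, segments then have capacity zero. For large $L$ there are therefore coaxial solid cylinders $E_1,E_2$ of capacity one and lengths $L$, $(1+\ep)L$, the second no thicker than the first. Both lie in a translate of $(1+\ep)E_1$, so one may take $\de=\ep$. But every translate of $E_2$ is at Hausdorff distance at least $\ep L/2$ from $E_1$.
\end{remark}

\begin{remark}
We expect that the logarithm for $n=2$ can be removed, but we have not proved this. We do not claim that the exponent $\nu$ is optimal. The constant $C$ comes from a compactness argument and is not explicit.
\end{remark}

The main difficulty is that the deficit is seen directly only far from the sets, where the level sets of the exterior functions are convex. In the equality case one moves inwards by analytic continuation \cite{CJL,A}, which cannot be expected to keep a sharp rate. We move inwards with the maximum principle instead, in three steps.

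First, let $v_1,v_2,v_0$ be the exterior functions of the two sets and of their combination, normalized to vanish on the sets. The known comparison bounds $v_0(\la y+(1-\la)z)$ by the maximum of $v_1(y)$ and $v_2(z)$. When the deficit is small, the maximum can be replaced by a power mean, at the cost of a factor $1+C\de$ (Proposition~\ref{prop:mean}). Second, we penalize $|y-z|^2$ in this comparison and slide a barrier built from two Green's functions of the linearized equation. At distance $h\gg\omega(\de)$ from $K$ this produces nearby points $y,z$ at which the comparison is almost an equality (Proposition~\ref{prop:near}). Third, we blow up at the scale of the actual error in (a). The three functions have the same limit, a power of this limit is convex, and an argument on the faces of $K$ gives a contradiction.

Several tools are borrowed. The equation for support functions of level sets is that of \cite{CS}. Convolutions by power means appear in \cite{S,ILS}, following \cite{ALL}. The choice of directions in Lemma~\ref{lem:touch} is the square root coupling familiar from \cite{IL}, and the argument on faces is that of Hyers and Ulam \cite{HU}.

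Section~\ref{sec2} lists the results we quote, and Section~\ref{sec3} contains three basic lemmas. Sections~\ref{sec4} and~\ref{sec5} carry out the first two steps. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec6} and~\ref{sec7}.

\section{Notation and capacities}\label{sec2}

We write $\la_1=\la$, $\la_2=1-\la$, $\la_*=\min\{\la_1,\la_2\}$, $E_0=\la_1E_1+\la_2E_2$, and
\[
M_q(s_1,s_2)=(\la_1s_1^q+\la_2s_2^q)^{1/q}.
\]
Positive constants $c,C$ depend only on $n,p,\la,D$ unless a subscript indicates otherwise. For $\xi\neq0$ let $\mathsf a(\xi)=I+(p-2)|\xi|^{-2}\xi\otimes\xi$, so that $\Delta_pf=|\nabla f|^{p-2}\tr(\mathsf a(\nabla f)\nabla^2f)$. Put
\[
\beta=\frac{p-n}{p-1}<1,\qquad F(r)=\frac{r^\beta-1}{\beta}\quad(p\neq n),\qquad F(r)=\log r\quad(p=n).
\]

Our $\Phi$ is the functional $\Phi_p$ of \cite{A} divided by $\Phi_p(\bar B)$. It is monotone, translation invariant and homogeneous of degree one. It satisfies \eqref{BM}, and $\Phi(E+\ep\bar B)\downarrow\Phi(E)$ as $\ep\downarrow0$ \cite[Theorems~A, B and Lemmas~4.10, 4.12, 4.14]{A}.

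Call a compact set $E$ \emph{regular} if every small ball centred on $E$ contains a ball of comparable radius lying in $E$. The sets $E+\ep\bar B$ are regular, and so are Minkowski combinations of regular sets. A regular set has a continuous \emph{exterior function} $v_E\geq0$. It vanishes on $E$, is $p$-harmonic off $E$ and $p$-subharmonic in $\R^n$, and satisfies
\begin{equation}\label{asym}
v_E(x)=F(|x|)-F(\Phi(E))+o(1)\qquad(x\to\infty).
\end{equation}
If $p<n$, then $v_E=|\beta|^{-1}\Phi(E)^\beta(1-u)$, where $u$ is the capacitary function. If $p\geq n$, then $v_E$ is a fixed multiple of the Green's function with pole at infinity. See \cite[Lemmas~3.9, 3.10, 3.12]{A}. Enlarging $E$ decreases $v_E$. The compact sets $E[t]=\{v_E\leq t\}$ satisfy \cite[Lemma~6.3]{A}
\begin{equation}\label{level}
F(\Phi(E[t]))=F(\Phi(E))+t\qquad(0<t<\sup v_E).
\end{equation}
If $E_1,E_2$ are regular, $\Phi(E_1)=\Phi(E_2)=1$, and $v_i=v_{E_i}$, then \cite[Theorem~C(a)]{A} and $\Phi(E_0)\geq1$ give
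\begin{equation}\label{max}
v_0(\la_1y+\la_2z)\leq\max\{v_1(y),v_2(z)\}\qquad(y,z\in\R^n).
\end{equation}

For $p$-harmonic functions we use the comparison principle, Harnack's inequality \cite{HKM}, Hopf's lemma \cite[Lemma~3.2]{A} and the interior $C^{1,\alpha}$ estimate \cite{T}. Where the gradient does not vanish they are real analytic \cite{L}, and Schauder estimates apply. A continuous function is $p$-superharmonic if $\Delta_p\varphi\leq0$ whenever a $C^2$ function $\varphi$ touches it from below with $\nabla\varphi\neq0$ \cite{JLM}. A locally uniformly bounded sequence of $p$-subharmonic functions is bounded in $W^{1,p}_{\rm loc}$, and a subsequence converges almost everywhere, together with its gradients, to a $p$-subharmonic function \cite[Theorem~1.17]{KM}. For linear equations we refer to \cite{GT}.

\section{Basic estimates}\label{sec3}

The first lemma follows from Alexandrov reflection.

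\begin{lemma}\label{lem:reflect}
Let $E$ be regular and $v=v_E$.
\begin{itemize}
\item[(a)] If $E\subset D\bar B$ and $|x|>2D$, then $F(|x|-2D)\leq v(x)+F(\Phi(E))\leq F(|x|+2D)$.
\item[(b)] If $|\theta|=1$, $E\subset\{x:\langle x-z,\theta\rangle\leq0\}$ and $0<s\leq r$, then
\[
\sup_{B(z,r)}v\leq Cv(z+r\theta),\qquad v(z+s\theta)\geq c\,\frac sr\,v(z+r\theta).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi$ be an open half-space missing $E$, and let $x\mapsto x^*$ be reflection in $\partial\Pi$. In $\Pi$ the function $v(x^*)$ is $p$-subharmonic and $v(x)$ is $p$-harmonic. They agree on $\partial\Pi$, and their difference tends to zero at infinity by \eqref{asym}. Hence $v(x^*)\leq v(x)$ in $\Pi$.

In (a) this gives $v(x')\leq v(x'')$ whenever $|x''|\geq|x'|+2D$. With $t=v(x)$ and the strong minimum principle we get $(|x|-2D)\bar B\subset E[t]\subset(|x|+2D)\bar B$, and \eqref{level} applies. In (b) it gives $v(x)\leq v(x+3r\theta)$ for $x\in B(z,r)$, so the first estimate follows from Harnack's inequality. The second is Hopf's lemma in $B(z+r\theta,r)$.
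\end{proof}

We say that a sequence of closed sets $S_j$ \emph{vanishes at} $x$ if $\Capa_p(S_j\cap\overline{B(x,r)},B(x,2r))\to0$ for some $r>0$. The choice of the outer ball is immaterial.

\begin{lemma}\label{lem:vanish}
Let $f_j\geq0$ be continuous, locally uniformly bounded and $p$-subharmonic, with $f_j=0$ on $S_j$ and $f_j$ $p$-harmonic off $S_j$. Suppose that $f_j\to f$ and $\nabla f_j\to\nabla f$ almost everywhere, where $f$ is $p$-subharmonic.
\begin{itemize}
\item[(a)] If $S_j$ vanishes at $x$, then $f$ is $p$-harmonic near $x$.
\item[(b)] If $f$ is positive and $p$-harmonic near $x$, then $S_j$ vanishes at $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The fields $|\nabla f_j|^{p-2}\nabla f_j$ converge weakly in $L^{p/(p-1)}_{\rm loc}$ to $|\nabla f|^{p-2}\nabla f$. Let $\chi$ be smooth with support near $x$. In (a), choose $\phi_j\to0$ in $W^{1,p}$ with $\phi_j=1$ near $S_j\cap\overline{B(x,r)}$. Test the equation for $f_j$ with $\chi(1-\phi_j)$ and pass to the limit.

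In (b), testing with $\chi(f_j-\ep)_+$ and letting $\ep\to0$ gives
\[
\int\chi|\nabla f_j|^p=-\int f_j|\nabla f_j|^{p-2}\langle\nabla f_j,\nabla\chi\rangle
\longrightarrow-\int f|\nabla f|^{p-2}\langle\nabla f,\nabla\chi\rangle=\int\chi|\nabla f|^p.
\]
So $f_j\to f$ strongly in $W^{1,p}$ near $x$. If $\chi=1$ near $x$, a fixed multiple of $\chi(f-f_j)$ is admissible for the capacity in question.
\end{proof}

The next lemma is the local computation behind both of our comparisons. Its error terms do not involve the Hessians of $f_1$ and $f_2$.

\begin{lemma}\label{lem:touch}
Let $q\geq1$, and let $f_1,f_2$ be positive and $p$-harmonic near $y,z$ respectively. Let $\Psi(x,V)$ be of class $C^2$, and suppose that
\[
\log M_q(f_1(y'),f_2(z'))\geq\Psi(\la_1y'+\la_2z',\,y'-z')
\]
for $(y',z')$ near $(y,z)$, with equality at $(y,z)$. At this point put $\xi=\Psi_x$, $a_i=(f_i/M_q)^q$ and $\alpha=|a_1-a_2|$. If $\xi\neq0$ and $\kappa=|\Psi_V|/|\xi|\leq\la_*/2$, then
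\begin{multline}\label{touch}
\tr(\mathsf a(\xi)\Psi_{xx})+(p-1)|\xi|^2\\
\leq C_q\Big[\kappa(\kappa+\alpha)\big(|\xi|^2+|\Psi_{xx}|\big)+(\kappa+\alpha)|\Psi_{xV}|+(\kappa+\alpha)^2|\Psi_{VV}|\Big].
\end{multline}
For $\Psi=\log W$, the left side equals $|\nabla W|^{2-p}W^{-1}\Delta_pW$, with derivatives taken in $x$.
\end{lemma}

\begin{proof}
Put $\phi_i=\log f_i$ and $\xi_i=a_i\nabla\phi_i$, and note that $\la_1a_1+\la_2a_2=1$. The first order conditions are $\xi_1=\xi+\Psi_V/\la_1$ and $\xi_2=\xi-\Psi_V/\la_2$. Thus $\xi_i\neq0$, the functions $\phi_i$ are smooth near the points, and $\tr(\mathsf a(\xi_i)\nabla^2\phi_i)=-(p-1)|\nabla\phi_i|^2$.

The second derivative of $\log M_q$ in a direction $(\eta_1,\eta_2)$ is
\[
\sum_i\la_ia_i\nabla^2\phi_i[\eta_i,\eta_i]+q\la_1\la_2a_1a_2\big(\langle\nabla\phi_1,\eta_1\rangle-\langle\nabla\phi_2,\eta_2\rangle\big)^2.
\]
Let $\mathsf s=\mathsf a^{1/2}$, so that $\mathsf s(\xi_i)\xi_i=\sqrt{p-1}\,\xi_i$. Take $\eta_i=a_i\mathsf s(\xi_i)e_k$ and sum over the standard basis $e_k$. The result is
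\begin{equation}\label{left}
-(p-1)\sum_i\la_ia_i|\xi_i|^2+(p-1)q\la_1\la_2a_1a_2|\xi_1-\xi_2|^2.
\end{equation}
Since $\sum\la_ia_i\xi_i=\xi+\la_1\la_2(a_1-a_2)(\xi_1-\xi_2)$, Jensen's inequality bounds \eqref{left} by
$-(p-1)|\xi|^2+C_q\kappa(\kappa+\alpha)|\xi|^2$.

The corresponding directions in $x$ and $V$ are $\Sigma e_k$ and $Ue_k$, where
\[
\Sigma=\sum_i\la_i\mathsf s(\xi_i)+\la_1\la_2(a_1-a_2)\big(\mathsf s(\xi_1)-\mathsf s(\xi_2)\big),\qquad U=a_1\mathsf s(\xi_1)-a_2\mathsf s(\xi_2).
\]
The function $\mathsf s$ is smooth and homogeneous of degree zero, and $\sum\la_i\xi_i=\xi$. Hence $|\Sigma-\mathsf s(\xi)|\leq C\kappa(\kappa+\alpha)$ and $|U|\leq C(\kappa+\alpha)$. The sum of the second derivatives of $\Psi$ in these directions therefore differs from $\tr(\mathsf a(\xi)\Psi_{xx})$ by at most the right side of \eqref{touch}. This sum does not exceed \eqref{left}.
\end{proof}

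\section{A comparison with power means}\label{sec4}

In this section and the next we assume that
\begin{equation}\label{standing}
\begin{gathered}
E_1,E_2\text{ are regular},\qquad 0\in E_i\subset D\bar B,\qquad\Phi(E_i)=1\quad(i=1,2),\\
\Phi(E_0)\leq1+\de,\qquad 0<\de\leq\de_0,
\end{gathered}
\end{equation}
where $\de_0>0$ is small in terms of $n,p,\la,D$.

\subsection{Distant level sets}
By Lemma~\ref{lem:reflect}(a), the functions
\[
R^{-\beta}\big(v_i(Rx)+F(\Phi(E_i))-F(R)\big),\qquad i=0,1,2,
\]
are within $CD/R$ of $F(|x|)$ on $\{1/8\leq|x|\leq20\}$ for large $R$. By interior estimates they converge to $F(|x|)$ in every $C^k$ norm on $\{1/4\leq|x|\leq10\}$ as $R\to\infty$, uniformly in the sets. Fix $R=R(n,p,D)\geq100D$ large. Then for $t\in J=[F(R/2),F(8R)]$ the sets $E_i[t]$ are smooth convex bodies of positive curvature. Their support functions $H_i(\theta,t)$ have uniformly bounded derivatives on $\Sp\times J$. For $H=H_i$, both $H_t$ and the matrix $b=\nabla_\theta^2H+HI$ are uniformly positive.

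As in \cite{CS}, the $p$-Laplace equation becomes
\begin{equation}\label{support}
H_{tt}=\mathcal F(H):=\frac{H_t^2}{p-1}\tr b^{-1}+b^{-1}[\nabla_\theta H_t,\nabla_\theta H_t].
\end{equation}
This equation is uniformly elliptic under our bounds. It is unchanged if $H$ is multiplied by a positive constant or a linear function of $\theta$ is added. Put $H_*=\la_1H_1+\la_2H_2$ and $\gamma=H_0-H_*$. Then $\gamma\geq0$ by \eqref{max}.

\begin{lemma}\label{lem:far}
Let $J'=[F(R),F(7R)]$. We have $\min_\theta\gamma(\theta,t)\leq C\de$ for every $t\in J$, and $\int_{\Sp\times J'}\gamma\leq C\de$. After a translation of $E_2$ by a vector of length at most $5D$,
\[
\|H_1-H_2\|_{C^2(\Sp\times J')}\leq C\sqrt\de.
\]
\end{lemma}

\begin{proof}
Let $m=\min_\theta\gamma(\theta,t)$. Then $E_0[t]\supset\la_1E_1[t]+\la_2E_2[t]+m\bar B$. By \eqref{BM} and \eqref{level},
\[
\Phi(E_1[t])+m\leq\Phi(E_0[t])\leq\Phi(E_1[t])+C\de,
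\]
which is the first assertion.

For $H=H_1,H_2,H_*$ put $X=H_tb^{-1}$ and $Y=b^{-1}\nabla_\theta H_t$. For vectors $\zeta_i$ and positive matrices $b_i$ with $\la$-averages $\zeta_*,b_*$, we have
\[
\sum_i\la_ib_i^{-1}[\zeta_i,\zeta_i]-b_*^{-1}[\zeta_*,\zeta_*]
=\sum_i\la_i\big|b_i^{1/2}(b_i^{-1}\zeta_i-b_*^{-1}\zeta_*)\big|^2.
\]
Applying this to each term of $\mathcal F$ gives
\[
Q:=(H_*)_{tt}-\mathcal F(H_*)\geq c\big(|X_1-X_2|^2+|Y_1-Y_2|^2\big).
\]
Subtracting from \eqref{support} for $H_0$, we get $\mathcal L\gamma=-Q\leq0$, where $\mathcal L$ is linear and uniformly elliptic with uniformly smooth coefficients. The weak Harnack inequality and the first assertion give $\int\gamma\leq C\de$ over $\Sp\times J''$, for any fixed compact interval $J''$ interior to $J$. Integrating the equation against a cutoff in $t$ then gives $\int Q\leq C\de$ over the same sets. Below, $J''$ is such an interval with $J'$ in its interior.

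By the definitions and \eqref{support},
\[
\nabla_\theta\log H_t=X^{-1}Y,\qquad\partial_t\log H_t=\frac{\tr X}{p-1}+X^{-1}[Y,Y],\qquad b=H_tX^{-1}.
\]
So the gradient of $\log((H_1)_t/(H_2)_t)$ is $O(\sqrt\de)$ in $L^2(\Sp\times J'')$. By Poincar\'e's inequality there is a constant $a$, with $c\leq a\leq C$, such that $\psi=H_1-aH_2$ satisfies $\|\psi_t\|_2\leq C\sqrt\de$. The formula for $b$ then gives $\|(\Delta_\theta+n-1)\psi\|_2\leq C\sqrt\de$. The kernel of $\Delta_\theta+n-1$ consists of the linear functions, so these two bounds yield a vector $x_0$ with $\|\psi-\langle x_0,\theta\rangle\|_2\leq C\sqrt\de$.

The function $\psi-\langle x_0,\theta\rangle$ is a difference of two solutions of \eqref{support}. Interior estimates therefore give the same bound in $C^2(\Sp\times J')$. In particular, each of $E_1[t]$ and $aE_2[t]+x_0$ lies in a translate of the other dilated by $1+C\sqrt\de$. Since $\Phi(E_1[t])=\Phi(E_2[t])$, we get $|a-1|\leq C\sqrt\de$. Finally, $|H_1-H_2|\leq4D$ by Lemma~\ref{lem:reflect}(a), so $|x_0|\leq5D$.
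\end{proof}

From now on $E_2$ is translated as in Lemma~\ref{lem:far}, and $E_0$ is translated accordingly. This does not change $\gamma$. All three sets lie in $K=\co(E_1\cup E_2)\subset6D\bar B$.

At the level $t=F(2R)$, choose $\theta$ minimizing $\gamma$. Let $y_*,z_*$ be the points of $\partial E_1[t]$, $\partial E_2[t]$ with outer normal $\theta$, and let $x_*=\la_1y_*+\la_2z_*$. The lemma gives
\begin{equation}\label{top}
\begin{gathered}
v_1(y_*)=v_2(z_*)\leq v_0(x_*)+C\de,\qquad|y_*-z_*|\leq C\sqrt\de,\\
3R/2\leq\dist(x_*,K)\leq5R/2.
\end{gathered}
\end{equation}

\subsection{The comparison}

\begin{proposition}\label{prop:mean}
There are constants $q>1$ and $C_0$ such that
\begin{equation}\label{mean}
v_0(\la_1y+\la_2z)\leq(1+C_0\de)\,M_q(v_1(y),v_2(z))\qquad\text{whenever }|\la_1y+\la_2z|\leq5R.
\end{equation}
\end{proposition}

\begin{proof}
Let $T=F(6R)$, so that $v_0\leq T$ on $5R\bar B$. For $s_1,s_2\geq0$ let $m(s_1,s_2)$ be the maximum of $v_0$ on $\la_1E_1[s_1]+\la_2E_2[s_2]$. Put $\bar s=\la_1s_1+\la_2s_2$ and $s=\max\{s_1,s_2\}$. We first show that, for a suitable $q$,
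\begin{equation}\label{outer}
m(s_1,s_2)\leq M_q(s_1,s_2)+C\de\qquad\text{if }T\leq s\leq F(13R/2).
\end{equation}
If $|s_1-s_2|$ is at most a small constant $\ep_1$, then Taylor's formula at $\bar s$ and Lemma~\ref{lem:far} give
\[
\la_1H_1(\theta,s_1)+\la_2H_2(\theta,s_2)\leq H_*(\theta,\bar s)+C\sqrt\de\,|s_1-s_2|+C|s_1-s_2|^2.
\]
Since $H_*\leq H_0$ and $(H_0)_t\geq c$, it follows that $m\leq\bar s+C_1|s_1-s_2|^2+C\de$. Now
\[
M_q=\bar s+\frac{(q-1)\la_1\la_2}{2\bar s}|s_1-s_2|^2+O_q(|s_1-s_2|^3).
\]
So there are $q_1$ and $0<\ep_2\leq\min\{\ep_1,\la_*/(2C_1)\}$ such that \eqref{outer} holds for $|s_1-s_2|\leq\ep_2$ and all $q\geq q_1$. If $|s_1-s_2|>\ep_2$, raise the smaller level to $s-\ep_2$. This gives $m\leq s-\la_*\ep_2/2+C\de$. Since $M_q\geq\la_*^{1/q}s$, \eqref{outer} holds in this case too once $q$ is large. We also require that $\la_*^{-1/q}T<F(13R/2)$.

Define
\[
w(x)=\inf\{M_q(v_1(y),v_2(z)):x=\la_1y+\la_2z\}.
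\]
The set $\{w\leq T\}$ is compact. On it the infimum is attained and $w$ is continuous. By \eqref{max} and \eqref{outer}, $v_0\leq(1+C_0\de)w$ wherever $w=0$ or $w=T$.

We claim that $w$ is $p$-superharmonic in $\{0<w<T\}$. Let $\varphi$ touch $w$ from below at $x$ with $\nabla\varphi(x)\neq0$, and let $(y,z)$ attain the infimum. If $v_1(y),v_2(z)>0$, then Lemma~\ref{lem:touch} with $\Psi=\log\varphi(x)$ gives $\Delta_p\varphi(x)\leq0$. If $v_1(y)=0$, then $\varphi(\la_1y+\la_2\,\cdot)$ touches the $p$-harmonic function $\la_2^{1/q}v_2$ from below at $z$, with the same conclusion. The case $v_2(z)=0$ is symmetric. This proves the claim.

Comparison now gives $v_0\leq(1+C_0\de)w$ on $\{w\leq T\}$. At the remaining points of $5R\bar B$ we have $v_0\leq T<w$.
\end{proof}

\section{Comparison near the sets}\label{sec5}

\subsection{The scale of the error}
Write $v=v_0$ and $d=\dist(\cdot,K)$, and let $\pi$ be the nearest point projection onto $K$. Let $h$ be the infimum of all $r>0$ such that
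\begin{gather}
\partial K\subset E_i+r\bar B\qquad(i=1,2),\label{h1}\\
\langle x-\pi(x),\nabla v(x)\rangle\geq\frac{v(x)}{2q}\qquad\text{whenever }r\leq d(x)\leq4R.\label{h2}
\end{gather}
Increasing $q$ preserves \eqref{mean}, and $v$ is almost radial where $R/2\leq d\leq4R$. So we may fix $q$ such that $h\leq R/2$. If $h>0$, both conditions hold with $r=h$. Our aim is to show that $h\leq C\omega(\de)$. In the rest of this section $h$ is positive and small.

On $\U_0=\{h<d<4R\}$, condition \eqref{h2}, interior estimates and Lemma~\ref{lem:reflect}(b) give
\begin{equation}\label{reg}
cv/d\leq|\nabla v|\leq Cv/d,\qquad|\nabla^kv|\leq C_kv/d^k,\qquad cd\leq v\leq T.
\end{equation}
Let $z\in\partial K$ have outer unit normal $\theta$, and let $0<r\leq10R$. Then
\begin{equation}\label{growth}
c\,\frac{d(x)}r\leq\frac{v(x)}{v(z+r\theta)}\leq C\Big(\frac{d(x)}r\Big)^{1/(2q)}\qquad\text{for }x\in\U_0\cap B(z,4r).
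\end{equation}
Indeed, by Lemma~\ref{lem:reflect}(b) and Harnack's inequality, $v(z+r\theta)$ is comparable to the value of $v$ at height $\min\{4r,4R\}$ on the normal ray through $x$. Along that ray, Lemma~\ref{lem:reflect}(b) gives the lower bound and integration of \eqref{h2} gives the upper bound.

Put $\varpi=|\nabla v|^{p-2}$ and $L\phi=\operatorname{div}(\varpi\,\mathsf a(\nabla v)\nabla\phi)$. This is the linearization of $\Delta_p$ at $v$, and
\begin{equation}\label{chain}
L(\chi(v))=(p-1)\chi''(v)|\nabla v|^p.
\end{equation}
By \eqref{reg}, on balls $B(x,cd(x))$ the operator $L/\varpi(x)$ is uniformly elliptic with scale invariant bounds on its coefficients. Finally, put
\[
\vartheta=(h/d)^{1/2}+\frac1{\log(1/h)},\qquad\mathcal P=\tau\,\varpi\vartheta d^{-2}.
\]

\subsection{Barriers}

\begin{lemma}\label{lem:barrier}
There are constants $\tau>0$ and $\Lambda\geq4$ with the following property. If $\Lambda h\leq d(\hat x)\leq R$, then there is a smooth function $\Theta\leq v$ on $\U_0$ such that
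\[
L\Theta\geq\mathcal P\Theta,\qquad\Theta\leq0\ \text{ on }\{d=2h\},\qquad\Theta(\hat x)\geq v(\hat x)/2.
\]
\end{lemma}

\begin{proof}
Write $\hat x=z+r_0\theta$, where $z=\pi(\hat x)$ and $r_0=d(\hat x)$. Let $r_k=2^kr_0$, stopping at the first index with $r_k\geq5R$. Put $m_k=v(z+r_k\theta)$ and $t_k=v/m_k$. Choose a partition of unity $\phi_k$ on $\U_0$, with $\phi_k$ supported in $B(z,4r_k)$, $|\nabla^j\phi_k|\leq Cr_k^{-j}$ for $j=1,2$, and $\phi_0(\hat x)=1$.

The function $\chi(t)=t/(1+\sqrt t)$ is concave, $0\leq\chi(t)\leq t$, and $t^2\chi''(t)\leq-ct^{3/2}$ on bounded intervals. Put
\[
f_k=m_k\big(\phi_kt_k^{1/2}+C_2\chi(t_k)\big).
\]
Off the support of $\phi_k$ we have $Lf_k\leq0$ by \eqref{chain}. On the support $t_k\leq C$, and \eqref{reg}, \eqref{chain} give
\[
Lf_k\leq m_k\varpi d^{-2}\Big(-c\phi_kt_k^{1/2}+C\frac d{r_k}t_k^{1/2}-cC_2t_k^{3/2}\Big).
\]
There $d/r_k\leq Ct_k$ by \eqref{growth}. For large $C_2$ we thus have $Lf_k\leq-c\varpi d^{-2}\phi_kvt_k^{-1/2}$ throughout $\U_0$.

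Let $\sigma=1/(4q)$. By \eqref{growth}, $2^{-k\sigma}t_k^{-1/2}\geq c(r_0/d)^\sigma$ on the support of $\phi_k$. Hence $f=\sum_k2^{-k\sigma}f_k$ satisfies
\[
f\geq cv(r_0/d)^\sigma,\qquad Lf\leq-c\varpi d^{-2}v(r_0/d)^\sigma,\qquad f(\hat x)\leq Cv(\hat x).
\]
Next, by \eqref{reg} and \eqref{chain}, the function $\tilde f=v\log(T/v)/\log(1/h)$ satisfies $0\leq\tilde f\leq Cv$ and $L\tilde f\leq-c\varpi d^{-2}v/\log(1/h)$.

Take $\Theta=v-c_1(f+\tilde f)$, with $c_1$ so small that $\Theta(\hat x)\geq v(\hat x)/2$. Since $(r_0/d)^\sigma\geq(h/d)^{1/2}$, we have $L\Theta\geq\mathcal Pv\geq\mathcal P\Theta$ for small $\tau$. The lower bound for $f$ gives $\Theta\leq0$ on $\{d=2h\}$ if $\Lambda$ is large.
\end{proof}

Let $\U_1=\{2h<d<3R\}$. Let $g_0$ be the Dirichlet Green's function of $-L$ in $\U_0$, and $g_1$ that of $-L+\mathcal P$ in $\U_1$. They are symmetric, and $0<g_1\leq g_0$ in $\U_1$. Fix $0<\eta<1$ and a point $\hat x$ with $\Lambda h\leq d(\hat x)\leq2\Lambda h$. Put
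\[
G_i=g_i(\cdot,\hat x)/v(\hat x),\qquad\U=\overline{\U_1}\setminus B(\hat x,\eta h).
\]

\begin{lemma}\label{lem:green}
There is a constant $c_*>0$ such that the following hold.
\begin{itemize}
\item[(a)] $G_0\leq C_\eta\,v\,d^{-n}$ on $\U$.
\item[(b)] $G_1(x_*)\geq3c_*G_0(x_*)\geq c$, where $x_*$ is as in \eqref{top}.
\item[(c)] If $x\in\U$ and $G_1(x)\geq c_*G_0(x)$, then $x\in\U_1$ and $|\nabla^kG_i(x)|\leq C_\eta G_0(x)d(x)^{-k}$ for $i=0,1$ and $k\leq2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in\overline{\U_1}$, and write $v,d$ for the values at $x$. The function $\sqrt v$ is a positive supersolution, so $\int g_0(x,\cdot)(-L\sqrt v)\leq\sqrt{v(x)}$. On $B(x,d/4)$ we have $-L\sqrt v\geq cv^{p-3/2}d^{-p}$. Harnack's inequality and $v\geq cd$ then give
\[
g_0(x,\cdot)\leq Cv^{2-p}d^{p-n}\leq Cv^2d^{-n}\qquad\text{on }\partial B(x,d/8).
\]
Since $Lv=0$, the maximum principle yields
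\begin{equation}\label{green}
g_0(x,x')\leq Cd(x)^{-n}v(x)v(x')\qquad\text{for }|x'-x|\geq d(x)/8.
\end{equation}
For $x\in\U$ we have $|x-\hat x|\geq c_\eta d(x)$. So (a) follows from \eqref{green} and, if $|x-\hat x|<d(x)/8$, a Harnack chain.

By \eqref{green}, $G_0(x_*)\leq C$. On $\{R/2<d<3R\}$ all coefficients are uniformly controlled, so $g_1(x_*,\cdot)\geq c$ on $\{d=R\}$. The maximum principle gives $g_1(x_*,\cdot)\geq c\Theta$ in $\{2h<d<R\}$, with $\Theta$ from Lemma~\ref{lem:barrier}. Evaluating at $\hat x$ gives $G_1(x_*)\geq c$. With $G_1\leq G_0$ this proves (b).

In (c), Harnack's inequality gives $G_1\leq G_0\leq CG_0(x)$ on $B(x,c_\eta d(x))$. The function $G_1$ is a subsolution of $L$ there and vanishes on $\partial\U_1$. The complement of $\U_1$ has uniformly positive density at scales below $d(x)$, because $K$ is convex. The boundary H\"older estimate and $G_1(x)\geq c_*G_0(x)$ therefore force $\dist(x,\partial\U_1)\geq c_\eta d(x)$. Interior Schauder estimates finish the proof.
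\end{proof}

\subsection{A penalized comparison}

\begin{proposition}\label{prop:near}
For each $0<\eta<1$ there is $\ep_0>0$ with the following property. Suppose that $0<h\leq\ep_0$, $\omega(\de)\leq\ep_0h$, and $\Lambda h\leq d(\hat x)\leq2\Lambda h$. Then there are $x,y,z\in B(\hat x,2\eta h)$ such that
\[
|v_1(y)-v_0(x)|+|v_2(z)-v_0(x)|\leq\eta\,v_0(x).
\]
\end{proposition}

\begin{proof}
For a pair $(y,z)$ write $x=\la_1y+\la_2z$ and $V=y-z$. Let $\ell=\eta h$ and
\[
N=(1+2C_0\de)M_{2q}(v_1(y),v_2(z)),\qquad Z=G_1(x)-\big(c_*+|V|^2/\ell^2\big)G_0(x).
\]
By \eqref{mean}, $N>v(x)$ for $x\in\U$. Also $Z>0$ implies $|V|<\ell$. Hence $(N-v(x))/Z$ attains a positive minimum $\ep$ over the pairs with $x\in\U$ and $Z>0$. For the pair $(y_*,z_*)$ we have $N-v\leq C\de$ by \eqref{top}. If $\ep_0$ is small we also have $|V|^2/\ell^2\leq c_*$ for this pair, so that $Z\geq c$ by Lemma~\ref{lem:green}(b). Thus $\ep\leq C\de$.

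Let $(y,z)$ be a minimizing pair. At this pair put
\[
\Gamma=\ep G_0(x)/v(x),\qquad\mu=\sqrt\Gamma\,d/\ell.
\]
Then $\Gamma\leq\mu^2$. Lemma~\ref{lem:green}(a) gives $\Gamma\leq C_\eta\de d^{-n}$, and so
\begin{equation}\label{mu}
\mu\leq C_\eta\sqrt\de\,h^{-1}d^{1-n/2}\leq C_\eta\ep_0\vartheta.
\end{equation}
For $n\geq3$ the last step uses $\de\leq(\ep_0h)^n$ and $(h/d)^{n/2-1}\leq(h/d)^{1/2}$. For $n=2$ it uses $\sqrt\de/h\leq\ep_0/\log(1/\de)\leq\ep_0/\log(1/h)$. In particular, $\mu$ and $\Gamma$ are small.

Let $a_1,a_2,\alpha$ be as in Lemma~\ref{lem:touch}, for the exponent $2q$. Since $N=v+\ep Z\leq(1+\Gamma)v$, inequality \eqref{mean} gives $M_{2q}\leq(1+\Gamma)M_q$. Moreover,
\[
1-(M_q/M_{2q})^{2q}=\la_1\la_2(\sqrt{a_1}-\sqrt{a_2})^2.
\]
Therefore
\begin{equation}\label{alpha}
\alpha\leq C\sqrt\Gamma,\qquad|v_1(y)/v(x)-1|+|v_2(z)/v(x)-1|\leq C(\sqrt\Gamma+\de).
\end{equation}
If $|x-\hat x|=\eta h$, this proves the proposition.

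Otherwise $x$ is interior to $\U$, by Lemma~\ref{lem:green}(c). We show that this is impossible. The function $W(x,V)=v(x)+\ep Z$ touches $N$ from below at $(y,z)$. Both $y$ and $z$ lie outside $K$, since $|V|<h$. Apply Lemma~\ref{lem:touch} to $\Psi=\log W-\log(1+2C_0\de)$. By \eqref{reg} and Lemma~\ref{lem:green}(c), $|\xi|$ is comparable to $1/d$, $|\Psi_{xx}|\leq Cd^{-2}$, and
\[
|\Psi_V|\leq\frac{C\Gamma}\ell,\qquad|\Psi_{xV}|\leq\frac{C_\eta\Gamma}{\ell d},\qquad|\Psi_{VV}|\leq\frac{C\Gamma}{\ell^2}.
\]
Thus $\kappa\leq C\mu\sqrt\Gamma$. With \eqref{alpha}, the right side of \eqref{touch} is at most $C_\eta\mu\Gamma d^{-2}$.

On the other hand, for fixed $V$ we have
\[
L(W-v)=\ep\mathcal PG_1\geq c_*\tau\,\varpi vd^{-2}\vartheta\Gamma.
\]
By \eqref{reg} and Lemma~\ref{lem:green}(c), $\Delta_pW$ differs from $L(W-v)$ by at most $C_\eta\varpi vd^{-2}\Gamma^2$. So the left side of \eqref{touch} is at least $(c\vartheta\Gamma-C_\eta\Gamma^2)d^{-2}$. Since $\Gamma>0$, we obtain $\vartheta\leq C_\eta(\mu+\Gamma)\leq C_\eta\mu$. For small $\ep_0$ this contradicts \eqref{mu}.
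\end{proof}

\section{Proof of Theorem A}\label{sec6}

\begin{proposition}\label{prop:h}
Under \eqref{standing}, the scale $h$ of Section~\ref{sec5} satisfies $h\leq C\omega(\de)$.
\end{proposition}

\begin{proof}
Suppose not. Then there are sets $E_{i,j}$, with convex hulls $K_j$ and exterior functions $v_{i,j}$, such that $h_j/\omega(\de_j)\to\infty$. Since $h_j\leq R/2$, we have $\de_j\to0$, and we may assume that $h_j\to h_\infty$. We pass to subsequences without further comment.

\smallskip\noindent\emph{Step 1. Blow-ups.}
Take any points $z_j\in\partial K_j$, with outer unit normals $\theta_j\to\theta$. For $i=0,1,2$ put
\[
f_{i,j}(\zeta)=\frac{v_{i,j}(z_j+h_j\zeta)}{v_{0,j}(z_j+h_j\theta_j)},\qquad S_{i,j}=\frac{E_{i,j}-z_j}{h_j}.
\]
Let $S$ be the local Hausdorff limit of $S_{1,j}\cup S_{2,j}$. It misses the half-space $\Pi=\{\langle\zeta,\theta\rangle>0\}$, and $s=\dist(0,S)\leq1$ by \eqref{h1}. Let $\mathcal B=B(0,3R/h_\infty)$, which is $\R^n$ if $h_\infty=0$. Let $\Omega$ be the component of $\mathcal B\setminus S$ containing $\Pi\cap\mathcal B$. Then $B(0,s)\subset\Omega$.

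By Lemma~\ref{lem:reflect}(b) and Harnack's inequality, the functions $f_{0,j}$ are locally uniformly bounded. They converge in $C^1_{\rm loc}(\Pi)$ to a positive function $f_0$. We claim that $f_{1,j}$ and $f_{2,j}$ are also locally uniformly bounded, and that
\begin{equation}\label{seed}
f_1=f_2=f_0\quad\text{and}\quad\nabla f_0\neq0\qquad\text{on some ball }\mathcal O\subset\Pi\cap\mathcal B,
\end{equation}
where $f_1,f_2$ denote their limits.

Suppose that $h_\infty=0$. Take $\mathcal O=B(3\Lambda\theta/2,\Lambda/4)$, and apply Proposition~\ref{prop:near} at $\hat x=z_j+h_j\zeta$ with $\zeta\in\mathcal O$. With $\eta$ fixed, it bounds $f_{1,j}$ and $f_{2,j}$ at a point near $\zeta$. Harnack's inequality and Lemma~\ref{lem:reflect}(b) then give local bounds everywhere. Letting $j\to\infty$ and then $\eta\to0$ shows that the limits agree at $\zeta$.

Suppose that $h_\infty>0$. By Lemma~\ref{lem:far}, the differences of the three support functions tend to zero in $L^1(\Sp\times J')$, and hence uniformly. So $v_{i,j}-v_{0,j}\to0$ uniformly on $\{3R/2<|x|<5R/2\}$. Choose $\mathcal O$ in the rescaled limit of this annulus; the local bounds follow as before. In both cases $\nabla f_0\neq0$ on $\mathcal O$ by \eqref{h2}.

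We may thus assume that $f_{i,j}$ and $\nabla f_{i,j}$ converge almost everywhere in $\R^n$, with $p$-subharmonic limits $f_i$. In $\Omega$, the functions $f_1,f_2$ are locally uniform limits, and they are positive and $p$-harmonic. By \eqref{mean},
\begin{equation}\label{limit}
f_0(\la_1y+\la_2z)\leq M_q(f_1(y),f_2(z))\qquad(y,z\in\Omega).
\end{equation}
At first this holds for each $y$ and almost every $z$. It extends to all $z$ because a $p$-subharmonic function equals its essential upper limit.

\smallskip\noindent\emph{Step 2. The three limits agree in $\Omega$.}
Consider the open set of points of $\Omega$ near which $f_0=f_1=f_2$ and the gradient is nonzero. Let $\Omega'$ be its component containing $\mathcal O$. By \eqref{limit}, $\rho=f_0^q$ is locally convex in $\Omega'$. It also satisfies
\[
\tr(\mathsf a(\nabla\rho)\nabla^2\rho)=(p-1)(1-1/q)|\nabla\rho|^2/\rho.
\]
Hence $|\nabla^2\rho|\leq C|\nabla\rho|^2/\rho$, and $\rho/|\nabla\rho|$ has bounded gradient in $\Omega'$.

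If $\Omega'\neq\Omega$, then some $x\in\Omega\setminus\Omega'$ is the endpoint of a segment otherwise contained in $\Omega'$. Along this segment $\rho/|\nabla\rho|$ stays bounded, so $\nabla f_1(x)=\nabla f_2(x)\neq0$. Thus $f_1,f_2$ are analytic in a ball about $x$, and they coincide there. In this ball $f_0\leq f_1$ by \eqref{limit}, with equality on $\Omega'$. Since $f_1$ is smooth with nonzero gradient, Hopf's barrier argument for the equation linearized at $f_1$ gives the strong comparison principle. So $f_0=f_1$ in the ball, and $x\in\Omega'$, a contradiction.

We conclude that $f_0=f_1=f_2=:f$ in $\Omega$, and that $f^q$ is locally convex there.

\smallskip\noindent\emph{Step 3. Nearest points.}
Let $b\in S$ with $|b|=s$. Then $b$ is the endpoint of a segment otherwise contained in $\Omega$: take a radius of $B(0,s)$ if $s>0$, and the direction $\theta$ if $s=0$. Suppose, by symmetry, that $b$ is a limit of points $b_j\in S_{1,j}$. Since $f_{1,j}(b_j)=0$, inequality \eqref{mean} gives, as in \eqref{limit},
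\[
f(\la_1b+\la_2z)\leq\la_2^{1/q}f(z)
\]
for $z$ on this segment. By iteration,
\begin{equation}\label{zero}
f\to0\text{ along a sequence of points of the segment tending to }b.
\end{equation}
So neither $f_1$ nor $f_2$ is $p$-harmonic near $b$. Otherwise it would vanish at $b$, and hence near $b$, although it is positive in $\Omega$. By Lemma~\ref{lem:vanish}(a),
\begin{equation}\label{thick}
\text{no subsequence of }S_{1,j}\text{ or of }S_{2,j}\text{ vanishes at }b.
\end{equation}
In particular, $\dist(b,S_{i,j})\to0$ for both $i=1$ and $i=2$.

\smallskip\noindent\emph{Step 4. The faces of $K_j$.}
Put $\psi_j=h_j^{-1}\dist(\cdot,E_{1,j}\cup E_{2,j})$. We claim that there are $\ep_j\to0$ such that
\begin{equation}\label{approx}
\psi_j(\la_1y+\la_2z)\leq\la_1\psi_j(y)+\la_2\psi_j(z)+\ep_j\qquad\text{whenever }[y,z]\subset\partial K_j.
\end{equation}
Take any segments $[y_j,z_j]\subset\partial K_j$ and put $x_j=\la_1y_j+\la_2z_j$. Blow up simultaneously at $x_j,y_j,z_j$, and mark the resulting objects with superscripts. Let $a\in S^y$ and $b\in S^z$ be nearest to the origin. By Step~3 there are $a_j\in S^y_{1,j}$ with $a_j\to a$. We have
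\[
\la_1a_j+\la_2S^z_{2,j}\subset S^x_{0,j}.
\]
By \eqref{thick} and the scaling of capacity, $S^x_{0,j}$ does not vanish at $\la_1a+\la_2b$. By Step~2 and Lemma~\ref{lem:vanish}(b), this point is not in $\Omega^x$. Hence
\[
s^x\leq|\la_1a+\la_2b|\leq\la_1s^y+\la_2s^z,
\]
which proves \eqref{approx}.

Suppose that $\psi_j\leq m$ at the ends of a segment in $\partial K_j$, and let $m'$ be its maximum on the segment. Every point of the segment has the form $\la_1y+\la_2z$, with $y,z$ on the segment and one of them an endpoint. So \eqref{approx} gives $m'\leq m+\ep_j/\la_*$. Every point of $\partial K_j$ is a convex combination of at most $n$ points of $E_{1,j}\cup E_{2,j}$ lying in a supporting hyperplane. By induction, $\psi_j\leq n\ep_j/\la_*$ on $\partial K_j$.

\smallskip\noindent\emph{Step 5. Conclusion.}
By Step~4, $s=0$ in every blow-up. Applying \eqref{thick} at the points of $\partial K_j$ farthest from $E_{1,j}$ or from $E_{2,j}$, we see that \eqref{h1} holds with $r=h_j/2$ for large $j$. By the minimality of $h_j$, equality must then hold in \eqref{h2} at some point $z_j+h_j\theta_j$, where $z_j\in\partial K_j$ and $\theta_j$ is an outer normal.

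Blow up at these points. The limit satisfies $\partial_\theta f(\theta)=f(\theta)/(2q)$. But $t\mapsto f(t\theta)^q$ is convex on $(0,2)$ by Step~2, and by \eqref{zero} it tends to zero along a sequence $t\downarrow0$. Its derivative at $t=1$ is therefore at least $f(\theta)^q$. That is, $\partial_\theta f(\theta)\geq f(\theta)/q$. Since $f(\theta)=1$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Assume \eqref{standing} first. Then (a) follows from \eqref{h1} and Proposition~\ref{prop:h}. For small $r>h$, integration of \eqref{h2} gives $v_0\leq Cr^{1/(2q)}$ on $\{d=r\}$. By the maximum principle the same bound holds on $K+r\bar B$. So \eqref{level} yields
\begin{equation}\label{hull}
\Phi(K+r\bar B)\leq1+C(\de+r^{1/(2q)}).
\end{equation}
Since $\omega(\de)\leq C\de^{1/(2n)}$, this gives (b) with $\nu=1/(4nq)$.

Now let $E_1,E_2$ be arbitrary, and translate them so that both contain $0$. If $\de$ is bounded below, the theorem is trivial for large $C$. Otherwise consider the regular sets
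\[
E_i^\ep=(E_i+\ep\bar B)/\Phi(E_i+\ep\bar B).
\]
They converge to $E_i$ in the Hausdorff distance, and their combination lies in $E_0+o(1)\bar B$. They therefore satisfy \eqref{standing} with $D+1$ in place of $D$ and with numbers $\de_\ep\to\de$. Along a subsequence the translation vectors converge. The convex hulls $K^\ep$ and their boundaries then converge to $K$ and $\partial K$, so (a) passes to the limit. For each small $r>C\omega(\de)$ we eventually have $K\subset K^\ep+r\bar B$, and (b) follows from \eqref{hull}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $r=C\omega(\de)$. By (a), $\co E_i\subset K\subset\co E_i+r\bar B$ for $i=1,2$, which gives the first assertion. The outer normal ray from a point of $\partial(\co E_i)$ meets $\partial K$ within distance $r$. Applying (a) at that point gives the second.
\end{proof}

\section{Proof of Theorem B}\label{sec7}

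Fix a unit vector $e$, and let $A=\bar B\setminus B(e,r)$. This set is regular. Put $v=v_A$ and $k=-F(\Phi(A))\geq0$, and let $\bar v(\rho)$ be the mean of $v$ on $\{|x|=\rho\}$. Since $A\supset(1-r)\bar B$, we have $v\leq-F(1-r)\leq Cr$ on the unit sphere. There $v$ vanishes outside $B(e,r)$, so $\bar v(1)\leq Cr^n$.

By the $C^1$ asymptotics at the start of Section~\ref{sec4}, the flux of $|\nabla v|^{p-2}\nabla v$ through large spheres is $|\Sp|$. Testing the equation with $\min\{v,t\}$ gives $\int_{\{v<t\}}|\nabla v|^p=|\Sp|\,t$. By Lemma~\ref{lem:reflect}(a), $v\leq F(\rho+2)+k$ on $B(0,\rho)$ for large $\rho$. Using the convexity of $|\cdot|^p$ at $\nabla F(|x|)$ and the identity $F'(s)^{p-1}=s^{1-n}$, we get
\[
F(\rho+2)+k\geq\frac1{|\Sp|}\int_{1<|x|<\rho}|\nabla v|^p\geq F(\rho)+p\big(\bar v(\rho)-F(\rho)-\bar v(1)\big).
\]
As $\rho\to\infty$, we have $F(\rho+2)-F(\rho)\to0$ and $\bar v(\rho)-F(\rho)\to k$. Hence $(p-1)k\leq p\bar v(1)\leq Cr^n$, and so $\Phi(A)\geq1-Cr^n$.

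Since $\la A+(1-\la)A\subset\bar B$, the set $E=A/\Phi(A)$ satisfies the required capacity bound. A compact convex set containing $A$ contains $(1-r^2/2)e$, so it has a boundary point $te$ with $t\geq1-r^2/2$. This point is at distance at least $r/2$ from $A$. Dilating by $1/\Phi(A)\geq1$ completes the proof. \qed

\end{document}
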